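# Centro-affine valuations with values in arbitrary representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge3$ we classify all $\mathrm{SL}(n)$-equivariant valuations on convex polytopes containing the origin in their interiors, with values in any finite-dimensional representation. No measurability, homogeneity or tensor symmetry is assumed. The measurable valuations come from the Euler characteristic and one explicit family of face moments. The others are described by additive functions, Kähler differentials and the Milnor $K$-theory of $\mathbb R$.

## 1. Introduction

Let $V=\mathbb R^n$ and $G=\mathrm{SL}(n,\mathbb R)$, and let $\mathcal P^n$ be the set of convex polytopes containing the origin in their interiors. A map $\mu$ on $\mathcal P^n$ is a *valuation* if
$$\mu(P\cup Q)+\mu(P\cap Q)=\mu(P)+\mu(Q)$$
whenever $P,Q,P\cup Q\in\mathcal P^n$. All representations of $G$ are real, finite-dimensional and continuous. A valuation with values in a representation is *equivariant* if $\mu(gP)=g\mu(P)$ for all $g\in G$.

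### 1.1 Previous results

Building on work of Ludwig [L1, L2], Haberl and Parapatits [HP2] proved that for $n\ge3$ every measurable equivariant valuation $\mathcal P^n\to V$ is a multiple of the moment vector. They also classified the measurable scalar valuations [HP1, HP2], and then the measurable valuations with values in the symmetric powers $S^pV$ [HP3]. To my knowledge, the last is the strongest previous result of this kind on $\mathcal P^n$.

Classifications without regularity are known on larger domains, where the origin may lie on the boundary. They cover scalars [LR2], vectors [ZM], covariant symmetric tensors [ZC], and contravariant tensors of order at most $n$ [LM]. As [LM] and [ZC] point out, these theorems are not known to imply the ones on $\mathcal P^n$.

We remove both restrictions in [HP3]: the representation is arbitrary, and no regularity is assumed. The first extension is new even for continuous valuations. The second is new even for scalars and vectors.

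### 1.2 The valuations

Write $P^*\subset V^*$ for the polar of $P$, and $|F|$ for the volume of a polytope $F$ in its affine hull. For a $k$-face $F$ of $P$, $0\le k\le n$, let $u_F\in\Lambda^kV$ be a unit $k$-vector parallel to $F$. Let $F^\circ$ be the intersection of $P^*$ with the normal cone of $P$ at $F$. It has dimension $n-k$.

Let $\mathrm{Add}$ be the space of additive maps $\mathbb R\to\mathbb R$, and $\mathrm{Der}$ the subspace of derivations. Put $\chi(P)=1$. For integers $p,m\ge0$, $\alpha\in\mathrm{Add}$ and $\partial\in\mathrm{Der}$, define
$$M_k^{p,m}(P)=\sum_{\dim F=k}u_F^{\otimes2}\otimes\int_Fx^p\,dx\otimes\int_{F^\circ}\xi^m\,d\xi\ \in\ (\Lambda^kV)^{\otimes2}\otimes S^pV\otimes S^mV^*,$$
$$C^p_\alpha(P)=\sum_{v\text{ vertex}}\alpha(|v^\circ|)\,v^p\in S^pV,\qquad \check C^p_\alpha(P)=C^p_\alpha(P^*)\in S^pV^*,$$
$$D_k^\partial(P)=\sum_{\dim F=k}\big(|F^\circ|\,\partial(|F|)-|F|\,\partial(|F^\circ|)\big)\,u_F^{\otimes2}.$$
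The $M_n^{p,0}$ are the moment tensors. Symmetrized versions of the $M_{n-1}^{p,m}$ occur in [HP3], and the $\check C^p_\alpha$ occur in [LM].

Two further valuations are arithmetic. For a field $\mathbb F$, let $K_*(\mathbb F)$ be its Milnor $K$-ring [M] tensored with $\mathbb Q$. It is generated by degree-one symbols $\{x\}$, $x\in\mathbb F^\times$, subject to $\{xy\}=\{x\}+\{y\}$ and $\{x\}\{1-x\}=0$. It is graded-commutative, and $\{-1\}=0$.

Let $\Omega$ be the space of Kähler differentials of $\mathbb R$ over $\mathbb Q$, and $\Omega^q=\Lambda^q_{\mathbb R}\Omega$. Its dual $(\Omega^q)^*$ is the space of alternating functions of $q$ real variables that are derivations in each variable.

Call a hyperplane *admissible* if it misses the origin. Call an $n$-polytope admissible if all its facet hyperplanes are admissible. Every $P\in\mathcal P^n$ can be dissected into admissible simplices: triangulate its boundary and cone from a generic interior point.

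Let $S=[v_0,\dots,v_n]$ be a positively oriented admissible simplex. Let $t_0,\dots,t_n$ be the barycentric coordinates of the origin, and let $\{\xi_i=1\}$ be the facet hyperplane opposite $v_i$. Put $\omega_i=v_i+dt_i/t_i-\xi_i$ and
$$\sigma(S)=\{t_1/t_0\}\cdots\{t_n/t_0\}\in K_n(\mathbb R),\qquad \Psi(S)=\bigwedge_{i=1}^n(\omega_i-\omega_0)\in\Lambda^n(V\oplus\Omega\oplus V^*).$$
We show in §5 that summing over dissections gives well-defined valuations $\sigma$ and $\Psi$ on $\mathcal P^n$. For $k+q+r=n$ and $\theta\in(\Omega^q)^*$, applying $\theta$ to the component of $\Psi$ in $\Lambda^kV\otimes\Omega^q\otimes\Lambda^rV^*$ gives
$$\Psi_\theta^{k,r}:\mathcal P^n\to\Lambda^kV\otimes\Lambda^rV^*.$$

### 1.3 Results

For a non-increasing $\nu\in\mathbb Z^n$, let $\Gamma_\nu$ be the irreducible representation of highest weight $\nu$. It depends only on $\nu$ modulo $\mathbf 1=(1,\dots,1)$. Exponents in a weight denote repeated entries.

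Let $\mathcal L$ be the set of non-increasing $\lambda\in\mathbb Z^n$ with no zero entry and with $\lambda_2,\dots,\lambda_{n-1}\in\{1,-1\}$. Each $\lambda\in\mathcal L$ is uniquely of the form
$$\lambda=(1^k,(-1)^{n-k})+(p,0,\dots,0,-m),\qquad p,m\ge0,$$
where $p=0$ if $k=0$, and $m=0$ if $k=n$. We put $M_\lambda=M_k^{p,m}$.

**Theorem A.** *Let $n\ge3$, and let $W$ be a representation of $G$. The equivariant valuations $\mathcal P^n\to W$ are exactly the finite sums of equivariant linear images of*
$$\chi,\quad M_k^{p,m},\quad C^p_\alpha,\quad \check C^p_\alpha,\quad D_k^\partial,\quad \Psi^{k,r}_\theta,\quad \kappa\circ\sigma\quad\big(\kappa\in\mathrm{Hom}(K_n(\mathbb R),\mathbb R)\big).$$
*More precisely, the equivariant valuations $\mathcal P^n\to\Gamma_\nu$ form a direct sum $\bigoplus_{\lambda\in\nu+\mathbb Z\mathbf 1}E_\lambda$. The summand $E_\lambda$ is zero unless $\lambda$ occurs in the table below. If it does, $E_\lambda$ is parametrized bijectively by the third column, through the projections to $\Gamma_\nu$ of the valuations in the fourth.*

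| Row | $\lambda$ | Parameters | Valuation | Potential |
|---|---|---|---|---|
| 1 | $(1^{n-1},1-p)$, $p\ge0$ | $\mathrm{Add}$, modulo linear maps if $p=1$ | $\check C^p_\alpha$ | $x_n^{-p}\alpha(\pi)$ |
| 2 | $(p-1,(-1)^{n-1})$, $p\ge0$ | $\mathrm{Add}$, modulo linear maps if $p=1$ | $C^p_\alpha$ | $x_1^p\alpha(1/\pi)$ |
| 3 | $(1^k,(-1)^{n-k})$, $2\le k\le n-2$ | $\mathbb R\oplus\mathrm{Der}$ | $cM_\lambda+D_k^\partial$ | $x^\lambda(c+\partial(\pi)/\pi)$ |
| 4 | all other $\lambda\in\mathcal L$ | $\mathbb R$ | $cM_\lambda$ | $cx^\lambda$ |
| 5 | all other $(1^k,0^q,(-1)^r)$, $1\le q<n$ | $(\Omega^q)^*$ | $\Psi_\theta^{k,r}$ | $x^\lambda\theta\big(\bigwedge_{i=k+1}^{k+q}dx_i/x_i\big)$ |
| 6 | $0$ | $\mathbb R\oplus\mathrm{Hom}(K_n(\mathbb R),\mathbb R)$ | $c\chi+\kappa\circ\sigma$ | $c\operatorname{sgn}\pi+\kappa(\{x_1\}\cdots\{x_n\})$ |

Here $\pi=x_1\cdots x_n$ and $x^\lambda=\prod x_i^{\lambda_i}$. The last column records values on boxes, up to a non-zero constant factor in each parameter; see §2.

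**Theorem B.** *Let $n\ge3$. The Borel measurable equivariant valuations $\mathcal P^n\to\Gamma_\nu$ have a basis consisting of the projections of the $M_\lambda$ with $\lambda\in\mathcal L\cap(\nu+\mathbb Z\mathbf 1)$, together with $\chi$ if $\Gamma_\nu$ is trivial. In particular, the dimension is at most two if $\Gamma_\nu$ is non-trivial. All these valuations extend to continuous equivariant valuations on the convex bodies containing the origin in their interiors.*

The case $\nu=(p,0,\dots,0)$ recovers the classifications of [HP2, HP3] for $n\ge 3$. The cases $\nu=(1,0,\dots,0)$ and $\nu=0$ of Theorem A read as follows.

**Corollary C.** *For $n\ge3$, the equivariant valuations $\mathcal P^n\to\mathbb R^n$ are exactly*
$$c\int_Px\,dx+\sum_{v\text{ vertex}}\alpha(|v^\circ|)\,v+\Psi^{1,0}_\theta(P),$$
*and the invariant valuations $\mathcal P^n\to\mathbb R$ are exactly*
$$c+\alpha(|P|)+\beta(|P^*|)+\kappa(\sigma(P)).$$
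*Here $c\in\mathbb R$, $\alpha,\beta\in\mathrm{Add}$, $\theta\in(\Omega^{n-1})^*$ and $\kappa\in\mathrm{Hom}(K_n(\mathbb R),\mathbb R)$.*

The families parametrized by $\theta$ and $\kappa$ are infinite-dimensional, since $\mathbb R$ has infinite transcendence degree.

We first show that a highest weight component is determined by its values on coordinate boxes (§3). A planar argument restricts these values (§4). We then construct the valuations in the table (§5) and show that there are no others (§6).

## 2. Preliminaries

### 2.1 An extension lemma

Let $\Pi_n$ be the group of boundedly supported functions $\mathbb R^n\to\mathbb Z$ that are constant on the cells of some finite arrangement of admissible hyperplanes, taken modulo null sets.

**Lemma 2.1.** *Every valuation $\mu$ on $\mathcal P^n$ with values in an abelian group extends uniquely to a homomorphism on $\Pi_n$ with $\mu(1_P)=\mu(P)$.*

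*Proof.* Let $\mathcal Z$ be the abelian group generated by symbols $[P]$, $P\in\mathcal P^n$, subject to the valuation relations. We show that $[P]\mapsto1_P$ defines an isomorphism $\mathcal Z\to\Pi_n$.

For $\xi\in V^*$, the maps $e_\xi[P]=[P\cap\{\xi\le1\}]$ are well-defined commuting idempotents on $\mathcal Z$. Put $y_\xi=1-e_\xi$. If $\eta\in[\xi,\xi']$, then $\{\eta\le1\}\subset\{\xi\le1\}\cup\{\xi'\le1\}$, so the valuation relation gives $y_\xi y_{\xi'}e_\eta=0$. For a finite set $J$, put $y_J=\prod_{\xi\in J}y_\xi$. It follows that the set of $\eta$ with $y_J=y_Jy_\eta$ is convex. Hence
$$y_J=y_Jy_\eta\qquad(\eta\in\operatorname{conv}J).\tag{2.1}$$

Fix $Q\in\mathcal P^n$ and a finite set $\Xi\subset V^*$. For $J\subset\Xi$, let $Q_J=Q\cap\{\xi\le1\text{ for }\xi\in\Xi\setminus J\}$. The element $z_J=y_J[Q_J]$ maps to the indicator of
$$C_J=\{x\in Q_J:\xi(x)>1\text{ for all }\xi\in J\}.$$
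Up to null sets, the non-empty $C_J$ are the cells of the arrangement inside $Q$. This proves surjectivity.

Expanding $1=\prod_{\xi\in\Xi}(e_\xi+y_\xi)$ shows that any element of $\mathcal Z$ is an integer combination of the $z_J$, for suitable $Q$ and $\Xi$. The $C_J$ are disjoint, and each is empty or has positive volume. So injectivity follows if $C_J=\emptyset$ implies $z_J=0$.

If $C_J=\emptyset$, then $\max_{x\in Q_J}\min_{\xi\in J}\xi(x)\le1$. By the minimax theorem, some $\eta\in\operatorname{conv}J$ satisfies $\eta\le1$ on $Q_J$. Then $y_\eta[Q_J]=0$, and (2.1) gives $z_J=0$. ∎

We use this extension throughout. By uniqueness, it preserves equivariance.

### 2.2 Leading coefficients

Call a real valuation *finite* if it equals $\ell\circ\mu$ for an equivariant valuation $\mu:\mathcal P^n\to W$ and some $\ell\in W^*$. If $\phi$ is finite, the translates $\phi(g\,\cdot)$ span a representation of $G$, and $g\mapsto\phi(gP)$ is continuous.

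Let $N\subset G$ be the group of lower unitriangular matrices. Up to scale, $\Gamma_\nu$ has a unique $N$-invariant linear form $\ell_\nu$. By the theorem of the highest weight, $\mu\mapsto\ell_\nu\circ\mu$ identifies the equivariant $\Gamma_\nu$-valued valuations with
$$E(\nu)=\{\phi\text{ finite and }N\text{-invariant}:\ \phi(tP)=t^\nu\phi(P)\text{ for diagonal }t\in G\}.$$

For the valuations of §1.2, the *leading coefficient* is obtained by taking, in the respective tensor factors, the coefficients of
$$e_1\wedge\dots\wedge e_k,\qquad e_1^p,\qquad (e_n^*)^m,\qquad e^*_{n-r+1}\wedge\dots\wedge e_n^*.$$
These linear forms are $N$-invariant, and in each row of the table the leading coefficient lies in $E(\lambda)$. This specifies the projections in Theorems A and B.

### 2.3 Boxes, potentials and slices

For $a,b\in\mathbb R^\times$, let $\langle a,b\rangle=1_{(a,\infty)}-1_{(b,\infty)}\in\Pi_1$. A *box* is a product $\langle a_1,b_1\rangle\otimes\dots\otimes\langle a_n,b_n\rangle\in\Pi_n$. The *box function* of $\phi$ is its restriction to boxes.

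A *potential* of $\phi$ is a function $\Phi$ on $(\mathbb R^\times)^n$ such that the box function equals $\Delta_1\cdots\Delta_n\Phi$. Here $\Delta_i$ takes the value at $x_i=b_i$ minus the value at $x_i=a_i$. By additivity, it suffices to check this when $a_i<0<b_i$ for all $i$. Terms independent of one of the variables may be dropped from a potential.

If $f:\Pi_1\to\mathbb R$ is additive and $f\langle2a,2b\rangle=2^jf\langle a,b\rangle$ with $j\neq0$, then
$$x\mapsto f\langle x,2x\rangle/(2^j-1)\quad\text{is a potential of }f.\tag{2.2}$$
Indeed, $\langle b,2b\rangle-\langle a,2a\rangle=\langle2a,2b\rangle-\langle a,b\rangle$.

For $i<j$, an *$(i,j)$-slice* of $\phi$ is the planar valuation in the coordinates $(x_i,x_j)$ obtained by taking products with a fixed box in the other coordinates. If $\phi\in E(\nu)$, its $(i,j)$-slices lie in the planar space $E(\nu_i-\nu_j,0)$.

## 3. Boxes determine the valuation

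Write $x=(x',x_n)$ and $H=1_{(0,\infty)}$. Let $B\in\Pi_{n-1}$, and let $h,h'$ be affine functions on $\mathbb R^{n-1}$ that are non-zero at the origin. Define the signed prism
$$[B;h,h'](x)=B(x')\big(H(x_n-h(x'))-H(x_n-h'(x'))\big)\in\Pi_n.$$
For a linear form $\eta$ on $\mathbb R^{n-1}$, let $u_\eta(x)=x+\eta(x')e_n$ and $w(B,\eta)=[B;1,1+\eta]$. Then
$$w(B,\eta+\eta')=w(B,\eta)+u_\eta w(B,\eta').\tag{3.1}$$
If $\phi$ is $N$-invariant, then $\gamma(B,\eta):=\phi(w(B,\eta))$ is therefore additive in $\eta$. Splitting a prism at $1+\eta$ and $1+\eta'$ gives, for $c,d\in\mathbb R^\times$,
$$\phi[B;c+\eta,d+\eta']=\phi[B;c,d]+\gamma(B,\eta')-\gamma(B,\eta).\tag{3.2}$$

**Proposition 3.1.** *Let $n\ge1$. A finite $N$-invariant valuation $\phi$ that vanishes on boxes is zero.*

*Proof.* We use induction on $n$, the case $n=1$ being trivial. Diagonal matrices normalize $N$ and permute boxes up to sign, so the weight components of $\phi$ satisfy the same hypotheses. We may thus assume that $\phi=\ell\circ\mu\in E(\nu)$ with $\ell=\ell_\nu$. The induction hypothesis, applied to $B\mapsto\phi[B;c,d]$, gives $\phi[B;c,d]=0$ for all $B,c,d$.

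Let $P$ be an admissible polytope with facet hyperplanes $\{\xi_i=1\}$. Call a vector $v$ *generic* for $P$ if the numbers $\xi_i(v)$ are non-zero and distinct. If $e_n$ is generic, the hyperplanes are graphs of affine functions $h_i=c_i+\eta_i$ with distinct non-zero $c_i$. The projections of the facets to $\mathbb R^{n-1}$ are bounded by hyperplanes $\{h_i=h_j\}$, so they are admissible.

Let $B_i$ be the indicators of these projections, with sign $+$ for lower facets and $-$ for upper facets. Then $\sum B_i=0$ and $1_P=\sum[B_i;h_i,1]$. By (3.2),
$$\phi(P)=-\sum_i\gamma(B_i,\eta_i)\qquad\text{if }e_n\text{ is generic for }P.\tag{3.3}$$

*Case 1: $\Gamma_\nu$ is trivial.* The right side of (3.3) does not change under vertical translation. By $G$-invariance, $\phi(P+v)=\phi(P)$ whenever both polytopes are admissible and $v$ is generic for $P$. Any two admissible translates are related in this way to a suitable third, so they have the same value.

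Consequently, admissible simplices of equal volume have equal values. A generic translate of a cube is dissected into $n!$ admissible simplices of equal volume. So $\phi$ vanishes on all admissible simplices, and $\phi=0$.

*Case 2: $\nu_1>\nu_n$.* We first show that $\gamma(B,\eta)$ is $\mathbb R$-linear in $\eta$. Write $u_\eta=\exp X_\eta$, and let $Y$ be the matrix unit $E_{1n}$. We have $\ell X_\eta=0$ and $[[Y,X_\eta],X_\eta]=-2\eta(e_1)X_\eta$. Hence, on $\Gamma_\nu$,
$$\ell YX_\eta^2=0,\qquad\ell Y(u_\eta-1)=\ell YX_\eta,\qquad \ell YX_{x_1}=(\nu_1-\nu_n)\ell.$$
By (3.1), $(u_{x_1}-1)w(B,\eta)=(u_\eta-1)w(B,x_1)$. Applying $\ell Y\mu$ gives
$$(\nu_1-\nu_n)\gamma(B,\eta)=\ell YX_\eta\,\mu(w(B,x_1)),$$
which is linear in $\eta$.

Suppose that $n=2$. Put $p=\nu_1-\nu_2$ and $f(B)=\gamma(B,x_1)$. Applying $\operatorname{diag}(t,1/t)$ and using linearity gives $f\langle ta,tb\rangle=t^{p+2}f\langle a,b\rangle$ for all $t\ne0$. By (2.2), $f\langle a,b\rangle=C\int_a^bx^{p+1}dx$ for a constant $C$. Thus (3.3) becomes
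$$\phi(P)=-C\oint_{\partial P}x_1^{p+1}dx_2=-C(p+1)\int_Px_1^p\,dx.$$
Both sides are continuous along $G$-orbits, so this holds for every $P\in\mathcal P^2$. Testing on boxes gives $C=0$.

Now suppose that $n\ge3$. For $g\in\mathrm{SL}(n-1)$ we have $g\,w(B,\eta)=w(gB,\eta\circ g^{-1})$. So $(\ell',\eta)\mapsto\ell'\mu(w(B,\eta))$ is bilinear when $\ell'$ ranges over the span of the forms $\ell\circ g$. This bilinear form is an $\mathrm{SL}(n-1)$-equivariant valuation of $B$. In particular, each $\gamma(\cdot,\eta)$ is finite.

We prove $\gamma(\cdot,x_i)=0$ by induction on $i<n$. For lower unitriangular $g\in\mathrm{SL}(n-1)$,
$$\gamma(gB,x_i)=\gamma(B,x_i\circ g)=\gamma(B,x_i),$$
because $x_i\circ g-x_i$ is a combination of $x_1,\dots,x_{i-1}$. If $B$ is a box, then $\gamma(B,x_i)$ is a value of an $(i,n)$-slice of $\phi$, so it vanishes by the planar case. The proposition in dimension $n-1$ now gives $\gamma(\cdot,x_i)=0$.

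Thus $\gamma=0$. By (3.3) and continuity along $G$-orbits, $\phi=0$. ∎

## 4. A planar lemma

**Lemma 4.1.** *Let $n=2$, $\phi\in E(p,0)$ and $t\in\mathbb R^\times$. Then $P\mapsto\phi(tP)-\phi(P)$ has a potential of the form*
$$\sum_{j=-1}^{p+1}c_jx^jy^{j-p}+x^p\alpha\Big(\frac1{xy}\Big)+y^{-p}\beta(xy),\qquad c_j\in\mathbb R,\quad\alpha,\beta\in\mathrm{Add}.\tag{4.1}$$

*Proof.* Write $\phi=\ell\circ\mu$, where $\mu$ has values in $S^p\mathbb R^2$ and $\ell(v^p)=v_1^p$. Write elements of $\mathrm{SL}(2)$ by columns as $g=(v,w)$.

A *step* is either a *slide* $(v,w)\to(v+sw,w)$ or a *turn* $(v,w)\to(v,w+sv)$. It has the form $g\to ge^{sX}$, with $X=E_{21}$ or $X=E_{12}$ respectively. Along a closed path of steps, the first columns trace a closed polygon whose edges lie on admissible lines. Its winding number therefore belongs to $\Pi_2$.

Let $h=\operatorname{diag}(t,1/t)$. Since elementary matrices generate $\mathrm{SL}(2)$, we may fix a path $\mathcal C$ from $I$ to $h$. If $g\to g'$ is a step, so is $gh\to g'h$. Let $Z(g,g')\in\Pi_2$ be the winding number of the closed path
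$$g\rightsquigarrow gh\to g'h\rightsquigarrow g'\to g,$$
where the first and third parts are $g\mathcal C$ and the reverse of $g'\mathcal C$. The function $Z$ is equivariant, antisymmetric, and additive along consecutive steps of the same kind. If a closed path traces $\partial P$ counterclockwise, the connecting paths cancel, so the sum of $Z$ over its steps is $1_{tP}-1_P$.

For either choice of $X$, the function $c(s)=\mu(Z(I,e^{sX}))$ satisfies
$$c(s+s')=c(s)+e^{sX}c(s').$$
The measurable solutions of this sheared Cauchy equation were found in [HP3]. We need all solutions.

The operator $\int_0^1e^{rX}dr$ is unipotent. So we can subtract a solution $\int_0^se^{rX}A\,dr$, with $A\in S^p\mathbb R^2$, to arrange that $c(1)=0$. Then $(e^X-1)c(s)=(e^{sX}-1)c(1)=0$. The remainder thus takes values in the line $\ker X$, and is therefore additive. This line is spanned by $e_2^p$ for slides and by $e_1^p$ for turns.

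For fixed $A$, the number $\ell(gA)$ is a form of degree $p$ in the first row $(v_1,w_1)$ of $g$. Hence there are forms $Q,Q'$ of degree $p$ and $\alpha,\beta\in\mathrm{Add}$ such that the value of $\phi\circ Z$ on a step from $(v,w)$ is
$$\int_0^sQ(v_1+rw_1,w_1)\,dr+\beta(s)w_1^p\quad\text{for a slide},$$
$$\int_0^sQ'(v_1,w_1+rv_1)\,dr+\alpha(s)v_1^p\quad\text{for a turn}.$$

Now trace the boundary of a coordinate rectangle, with $v=(x,y)$. On horizontal edges $w=(-1/y,0)$, and on vertical edges $w=(0,1/x)$. Horizontal and vertical edges contribute the increments of, respectively,
$$\Phi_1=-y\int_0^xQ(u,-1/y)\,du+(-1/y)^p\beta(-xy),\qquad \Phi_2=xy\,Q(x,0)+0^p\beta(xy),$$
where $0^0=1$. A turn from vertical to horizontal at $(x,y)$ has $s=-1/(xy)$ and contributes
$$\Phi_3=\int_0^{-1/(xy)}Q'(x,rx)\,dr+x^p\alpha\big(-1/(xy)\big).$$
The opposite turn contributes $-\Phi_3$. So $-\Phi_1+\Phi_2+\Phi_3$ is a potential, and it has the form (4.1). ∎

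## 5. Construction of the valuations

### 5.1 Face sums

**Lemma 5.1.** *Fix $k$. For each affine $k$-plane $A$, with direction $L$, let $\Theta_A(f,f')$ be biadditive. Here $f$ and $f'$ are integer combinations of indicators of polytopes in $A$ and in $L^\perp\subset V^*$ respectively, modulo null sets. Then*
$$P\mapsto\sum_{\dim F=k}\Theta_{\operatorname{aff}F}(1_F,1_{F^\circ})$$
*is a valuation on $\mathcal P^n$.*

*Proof.* Let $h_P$ be the support function. Put $\mathbf n_P(x,\xi)=1$ if $x\in P$ and $\xi(x)=h_P(\xi)\le1$, and $\mathbf n_P(x,\xi)=0$ otherwise. This is a valuation in $P$. For $x\in P\cap Q$, use $h_{P\cup Q}=\max(h_P,h_Q)$ and $h_{P\cap Q}=\min(h_P,h_Q)$. For $x\in P\setminus Q$, use that $P$ and $P\cup Q$ have the same normal cone at $x$.

Almost everywhere on $A\times L^\perp$, the function $\mathbf n_P$ equals $1_F\otimes1_{F^\circ}$ if $A$ is the affine hull of a $k$-face $F$, and equals zero otherwise. Subdividing both factors into common cells shows that $\Theta_A$ respects every almost-everywhere integer relation between product functions. Now sum over $A$. ∎

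Thus $M_k^{p,m}$, $C_\alpha^p$ and $D_k^\partial$ are valuations. So is $\check C^p_\alpha$, since polarity exchanges convex unions and intersections.

An element $g\in G$ multiplies volumes in both $L$ and $L^\perp=(V/L)^*$ by $\delta=\|gu_F\|$, and $u_{gF}=\pm gu_F/\delta$. This gives equivariance. For $D_k^\partial$, note that $t\,\partial s-s\,\partial t$ is multiplied by $\delta^2$ when $s$ and $t$ are multiplied by $\delta$.

Consider the box $\prod[a_i,b_i]$ with $a_i<0<b_i$. Only faces parallel to $e_1,\dots,e_k$ contribute to the leading coefficients of $M_k^{p,m}$ and $D_k^\partial$. Such a face is given by choices $x_i\in\{a_i,b_i\}$ for $i>k$, and
$$F^\circ=\operatorname{conv}(0,e^*_{k+1}/x_{k+1},\dots,e_n^*/x_n).$$
The leading coefficient of $M_\lambda$ is therefore
$$\frac{m!}{(p+1)(m+n-k)!}\prod_{i=1}^n\big(b_i^{\lambda_i}-a_i^{\lambda_i}\big).$$
By biadditivity, the leading coefficient of $(n-k)!\,D_k^\partial$ has the potential
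$$Y\partial X-X\partial Y=x^\lambda\partial(\pi)/\pi,\qquad X=x_1\cdots x_k,\quad Y=(x_{k+1}\cdots x_n)^{-1}.$$
For $C^p_\alpha$, the case $k=0$ of the formula for $F^\circ$ gives the potential $x_1^p\alpha(1/\pi)/n!$.

Finally, $\check C^p_\alpha(P)=\sum_F\alpha(|\operatorname{conv}(0,F)|)\,\xi_F^p$, summed over the facets $F\subset\{\xi_F=1\}$. Its leading coefficient has the potential $x_n^{-p}\alpha(\pi)/n$ if $p\ge1$, and $\alpha(\pi)$ if $p=0$. This verifies the last column in rows 1–4.

### 5.2 The valuations $\sigma$ and $\Psi$

The next lemma is a variant of a theorem of Ludwig and Reitzner [LR1].

**Lemma 5.2.** *Let $f$ be an alternating function of $d+1$ points of $\mathbb R^d$, with values in an abelian group, that vanishes on affinely dependent tuples. Suppose that*
$$f(v_0,v_1,\dots)=f(v,v_1,\dots)+f(v_0,v,\dots)\quad\text{for }v=sv_0+(1-s)v_1,\ s\in\mathbb R.\tag{5.1}$$
*If the simplices $S_j$ are positively oriented and $\sum n_j1_{S_j}=0$ almost everywhere, then $\sum n_jf(S_j)=0$.*

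*Proof.* For a simplex $S$ and a point $z$, let $S_i^z$ be obtained by replacing $v_i$ by $z$. We claim that $f(S)=\sum_if(S_i^z)$. Use induction on the number of non-zero barycentric coordinates $t_i$ of $z$. The claim is clear if $z$ is a vertex. Otherwise we may assume that $t_0\ne0,1$, and write $z=t_0v_0+(1-t_0)z'$. The point $z'$ has fewer non-zero coordinates with respect to both $S$ and $S_0^z$. By (5.1),
$$f(S)=\sum_{i\ge1}f(S_i^{z'})=\sum_{i\ge1}\Big(f(S_i^z)+f\big((S_0^z)_i^{z'}\big)\Big)=\sum_{i\ge0}f(S_i^z).$$

Fix $z$. By the claim, $f(S)$ is the sum of $f(z,F)$ over the oriented facets $F$ of $S$. On each hyperplane, $f(z,\cdot)$ satisfies the hypotheses in dimension $d-1$. The signed sum of the indicators of the facets lying in that hyperplane is the jump of $\sum n_j1_{S_j}$ across it, which is zero. The lemma follows by induction on $d$, the case $d=0$ being trivial. ∎

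We apply this to a symbol of the kind used by Suslin [S] in the homology of $\mathrm{GL}(n)$. It refines the canonical form of a polytope [ABL].

Fix $0\le k\le n$, and let $\mathbb F=\mathbb R(z_1,\dots,z_n,\zeta_1,\dots,\zeta_k)$ be a rational function field. Adjoin to $K_*(\mathbb F)$ an anticommuting variable $\varepsilon$ of degree one, and write $[x]=\varepsilon+\{x\}$. Put $\rho(x)=1+\zeta_1x_1+\dots+\zeta_kx_k$.

Let $k\le d\le n$. For affinely independent $v_0,\dots,v_d\in\mathbb R^d$, let $t_i(z)$ be the barycentric coordinates of $(z_1,\dots,z_d)$, and define
$$\tau_i=\rho(v_i)t_i(z),\qquad\Sigma(v_0,\dots,v_d)=[\tau_0]\cdots[\tau_d]=[\tau_0]\{\tau_1/\tau_0\}\cdots\{\tau_d/\tau_0\}.$$
Put $\Sigma=0$ on dependent tuples. Then $\Sigma$ is alternating.

**Additivity.** It suffices to check (5.1) for independent tuples and $s\ne0,1$. Put
$$r=\frac{s\rho(v_0)}{\rho(v)},\qquad A=\frac{\rho(v)t_0(z)}s,\qquad B=\frac{\rho(v)t_1(z)}{1-s},\qquad C=B-A.$$
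For the three simplices in (5.1), the pair $(\tau_0,\tau_1)$ equals
$$(rA,(1-r)B),\qquad(A,(1-r)C),\qquad(-rC,B),$$
and the other $\tau_i$ agree. Since $\{r\}\{1-r\}=0$,
$$[rA][(1-r)B]-[A][(1-r)C]-[-rC][B]=[A][B]-[A][C]-[C][B]=\{-A/C\}\{B/C\}.$$
This vanishes because $-A/C+B/C=1$. By Lemma 5.2, $\Sigma$ extends additively to all $d$-polytopes in $\mathbb R^d$. For $d=n$, the coefficient $\Sigma'$ of $\varepsilon$, written on the left, is therefore a valuation on $\mathcal P^n$ with values in $K_n(\mathbb F)$.

**Specialization.** For $x\in\mathbb F^\times$, let $c(x)\in\mathbb R^\times$ be the quotient of the coefficients of the lexicographically lowest monomials in its numerator and denominator. The map $c$ is multiplicative. For $x\ne0,1$, either $c(x)=1$, or $c(1-x)$ is one of $1$, $-c(x)$, $1-c(x)$. So $c$ induces a homomorphism $K_*(\mathbb F)\to K_*(\mathbb R)$. It sends $\Sigma'(S)$ to $\sigma(S)$ for every admissible simplex $S$. Hence $\sigma$ is a well-defined valuation.

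Likewise, $\{x\}\mapsto dx/x$ maps $K_*(\mathbb F)$ to the exterior algebra of
$$\Omega_{\mathbb F/\mathbb Q}=\mathbb F\otimes_{\mathbb R}\big(\operatorname{span}(d\zeta_i)\oplus\Omega\oplus\operatorname{span}(dz_i)\big).$$
Identify $d\zeta_i$ with $e_i$ and $dz_i$ with $e_i^*$. For an admissible simplex, $t_i(z)=t_i(0)(1-\xi_i(z))$. So $d\tau_i/\tau_i$ is regular at $z=\zeta=0$, and its value there is $\omega_i$ modulo $e_{k+1},\dots,e_n$. Taking $k=n$ shows that $\Psi$ is a well-defined valuation.

The invariance of $\sigma$ and the equivariance of $\Psi$ are clear from their formulas on simplices.

**Values on boxes.** For a $d$-simplex $S$ with $k\le d<n$, we claim that
$$\Sigma(S\times[a,b])=\Sigma(S)\Big\{\frac{z_{d+1}-a}{z_{d+1}-b}\Big\}.\tag{5.2}$$
Order the vertices of $S$ positively, and triangulate the prism by the simplices
$$[(v_0,a),\dots,(v_j,a),(v_j,b),\dots,(v_d,b)],\qquad 0\le j\le d.$$
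The $j$th simplex has orientation $(-1)^{d-j}$. For $0\le j\le d+1$, put
$$y_j=\sum_{i\ge j}t_i(z)-\frac{z_{d+1}-a}{b-a}.$$
The two middle vertices of the $j$th simplex have barycentric coordinates $y_j$ and $-y_{j+1}$, with sum $t_j(z)$. The other coordinates are unchanged. With $r=y_j/t_j(z)$, the factor $[\tau_j]$ of $\Sigma(S)$ is thus replaced by
$$[r\tau_j][(1-r)\tau_j]=[\tau_j]\{y_{j+1}/y_j\}.$$
Moving the last symbol to the far right cancels the orientation sign. The sum over $j$ telescopes to $\Sigma(S)\{y_{d+1}/y_0\}$, which is (5.2).

Taking $k=0$ shows that $\sigma(\prod[a_i,b_i])=\{a_1/b_1\}\cdots\{a_n/b_n\}$. Since $\chi$ has the potential $2^{-n}\operatorname{sgn}\pi$, this verifies row 6.

For general $k$, (5.2) gives, modulo $e_{k+1},\dots,e_n$,
$$\Psi\Big(\prod_{i\le n}[a_i,b_i]\Big)\equiv\Psi\Big(\prod_{i\le k}[a_i,b_i]\Big)\wedge\bigwedge_{i>k}\Big(\frac{da_i}{a_i}-\frac{db_i}{b_i}+\Big(\frac1{b_i}-\frac1{a_i}\Big)e_i^*\Big).$$
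The first factor is formed in dimension $k$. Its coefficient of $e_1\wedge\dots\wedge e_k$ is $k!$ times volume, as one sees on simplices. This verifies row 5, with constant factor $(-1)^qk!$.

## 6. Proof of Theorem A

By complete reducibility, it suffices to determine $E=E(\nu)$. Proposition 3.1 identifies $E$ with a space of box functions.

### Step 1. Decomposition by degree

For $t\in\mathbb R^\times$, let $T_i(t)$ be the operator on box functions that replaces $\langle a_i,b_i\rangle$ by $\langle ta_i,tb_i\rangle$. The weight condition gives
$$T_i(t)\phi=t^{\nu_i-\nu_j}T_j(t)\phi\qquad(\phi\in E).\tag{6.1}$$
For $t>0$, the operator $T_i(t)$ is composition with the dilation of the $i$th coordinate. It preserves $E$, because $T_i(t)\phi$ is a multiple of $\phi(t^{1/n}\,\cdot)$.

Put $\delta_{ij}=T_i(2)T_j(2)$. Under $(x,y)\mapsto(2x,2y)$, the terms of (4.1) are eigenfunctions with eigenvalues
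$$2^{2j-p},\qquad2^{p-2},\qquad2^{2-p}\tag{6.2}$$
respectively. Applying Lemma 4.1 to all $(1,2)$-slices shows that $\delta_{12}$ is annihilated on $E$ by a polynomial with positive real roots. By (6.1), all the $\delta_{ij}$ and $T_i(4)$ are positive multiples of $\delta_{12}$ on $E$.

Therefore $E$ is a finite direct sum of generalized eigenspaces $E_\lambda$, with $\lambda\in\nu+\mathbb R\mathbf 1$. On $E_\lambda$, the only eigenvalue of $T_i(4)$ is $4^{\lambda_i}$, and that of $\delta_{ij}$ is $2^{\lambda_i+\lambda_j}$.

The potentials computed in §5 show that the valuations in the table belong to the indicated $E_\lambda$. We must show conversely that every non-zero $\phi\in E_\lambda$ has a potential from the table.

### Step 2. The possible weights

Let $i<j$ and $\lambda_i+\lambda_j\ne0$. Then $\delta_{ij}-1$ is invertible on $E_\lambda$. By Lemma 4.1, every $(i,j)$-slice of $\phi$ has a potential (4.1) with $p=\lambda_i-\lambda_j$. Only terms with eigenvalue $2^{\lambda_i+\lambda_j}$ contribute. By (6.2), the pair $(i,j)$ is of one of three types:

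- **(a)** $\lambda_j=-1$, and each slice has a potential $x^{\lambda_i+1}\alpha(1/(xy))$.
- **(b)** $\lambda_i=1$, and each slice has a potential $y^{\lambda_j-1}\beta(xy)$.
- **(c)** $\lambda_j\ne-1$ and $\lambda_i\ne1$, and each slice has a potential $cx^{\lambda_i}y^{\lambda_j}$. Since some slice is non-zero, $\lambda_i\ge-1$ and $\lambda_j\le1$ are non-zero integers.

In (a) and (b), the monomial has been absorbed into $\alpha$ or $\beta$.

Suppose that $\lambda\ne0$. Since $n\ge3$, some pair has non-zero sum, so $\lambda\in\mathbb Z^n$. Additive functions are $\mathbb Q$-linear, so this pair and (6.1) give
$$T_l(t)\phi=t^{\lambda_l}\phi\qquad(1\le l\le n)\tag{6.3}$$
for all $t\in\mathbb Q^\times$.

Every pair $i<j$, including those with sum zero, satisfies $\lambda_i\ge-1$ and $\lambda_j\le1$. Hence $\lambda\in\mathcal L$ if no entry is zero. A zero entry and a non-zero entry must form a pair of type (a) or (b). So if $\lambda$ has $q\ge1$ zero entries, then $\lambda=(1^k,0^q,(-1)^r)$.

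Put $I_i=\langle x_i,2x_i\rangle$ if $\lambda_i\ne0$, and $I_i=\langle1,x_i\rangle$ if $\lambda_i=0$. By (2.2),
$$\Phi(x)=\phi(I_1\otimes\dots\otimes I_n)\prod_{\lambda_i\ne0}(2^{\lambda_i}-1)^{-1}\tag{6.4}$$
is a potential of $\phi$. This also holds for $\lambda=0$.

### Step 3. At most one zero entry

Let $l$ be the position of the zero entry, or any position if there is none. Define $f$ by $\Phi(1,\dots,s,\dots,1)=s^{\lambda_l}f(s)$, with $s$ in position $l$. The weight condition gives
$$\Phi(x)=x^\lambda f(\pi)\quad\text{if }q=0,\qquad\Phi(x)=x^\lambda\big(f(\pi)-f(\pi/x_l)\big)\quad\text{if }q=1.$$
In both cases $x^\lambda f(\pi)$ is a potential.

Take a pair with non-zero sum, containing $l$ if $q=1$, and insert its slice potential into (6.4). We obtain:

- in type (a), $f(s)=s\alpha(1/s)+\text{const}$, so $sf(1/s)$ is additive;
- in type (b), $f(s)=\beta(s)/s+\text{const}$, so $sf(s)$ is additive;
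- in type (c), $f$ is constant.

Here additive functions are given the value $0$ at $0$.

In row 1, use the pair $(1,2)$ if $p\ne1$ and the pair $(1,n)$ if $p=1$. It has type (b), which gives the stated potential. In row 2, use the pair $(n-1,n)$ or $(1,n)$ in the same way. It has type (a).

In row 4, either $\lambda_1\ge2$ and $\lambda_2=1$, or $\lambda_{n-1}=-1$ and $\lambda_n\le-2$. So there is a pair of type (c), and $f$ is constant.

In row 3, and in row 5 with $q=1$, both types (a) and (b) occur. The resulting functional equation is due to Kurepa [K], and is solved as follows. Put $\partial(s)=s(f(s)-f(1))$. Then $\partial$ is additive, $\partial(1)=0$, and $\partial(s)/s^2$ is additive as a function of $1/s$. From $\frac1{s(s+1)}=\frac1s-\frac1{s+1}$ we get
$$\partial(s^2+s)=(s+1)^2\partial(s)-s^2\partial(s+1)=(2s+1)\partial(s).$$
Thus $\partial(s^2)=2s\,\partial(s)$, and polarization shows that $\partial$ is a derivation. So $x^\lambda(f(1)+\partial(\pi)/\pi)$ is a potential, as required in row 3. If $q=1$, dropping the terms independent of $x_l$ leaves $x^\lambda\partial(x_l)/x_l$, as required in row 5.

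### Step 4. At least two zero entries

Let $i<j$ with $\lambda_i=\lambda_j=0$, and let $t>0$. The element $(T_i(t)T_j(t)-1)\phi$ lies in $E_\lambda$, and its $(i,j)$-slices have potentials (4.1) with $p=0$. Only the constant term has eigenvalue $1$, so this element is zero. By (6.1), equation (6.3) therefore holds for all real $t>0$. In particular the $(i,j)$-slices, which are $\mathrm{SL}(2)$-invariant, are $\mathrm{GL}^+(2)$-invariant.

If $\lambda\ne0$, then (6.3) also holds for $t=-1$. If $\lambda=0$, consider the box function $\psi=\frac12(1-T_1(-1))\phi$. It satisfies $T_l(t)\psi=\operatorname{sgn}(t)\psi$ for all $l$ and $t$. Hence it has the potential
$$2^{-n}\psi\Big(\bigotimes_l\langle-x_l,x_l\rangle\Big)=c\operatorname{sgn}\pi.$$
So $\psi$ is the box function of a multiple of $\chi$, which we subtract from $\phi$.

In either case, (6.3) now holds for all $t\in\mathbb R^\times$. Since $\langle1,xy\rangle=\langle1,x\rangle+\langle x,xy\rangle$, we obtain
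$$\Phi(x)=x^\lambda L(x_{k+1},\dots,x_{k+q}),$$
where $L$ is a homomorphism $\mathbb R^\times\to\mathbb R$ in each variable. The rotation $(x,y)\mapsto(y,-x)$ sends $\langle1,a\rangle\otimes\langle1,b\rangle$ to $\langle1,b\rangle\otimes\langle-a,-1\rangle$. Hence $L$ is alternating.

*Suppose that $\lambda\ne0$.* Then $(1,k+1)$ is a pair of type (b), or $(k+1,n)$ is a pair of type (a). As in Step 3, one of the functions $sL(s,\dots)$ and $sL(1/s,\dots)$ is additive in $s$. They differ only by sign. The homomorphism property of $L$ is the Leibniz rule for $sL(s,\dots)$. Thus $y_1\cdots y_qL(y_1,\dots,y_q)$ is alternating and a derivation in each variable. It equals $\theta(dy_1\wedge\dots\wedge dy_q)$ for some $\theta\in(\Omega^q)^*$, which gives row 5.

*Suppose that $\lambda=0$.* Consider the $(1,2)$-slice with remaining intervals $\langle1,x_i\rangle$, and suppress $x_3,\dots,x_n$ from the notation. Let $\gamma$ be the function associated with this slice in §3. Invariance under $\operatorname{diag}(1,2)$ gives $\gamma(B,\eta)=\gamma(B,2\eta)$, so $\gamma=0$.

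Let $a,c\notin\{0,1\}$ with $a+c<1$. The triangle $\{x\ge a,\ y\ge c,\ x+y\le1\}$ and its image under the above rotation are
$$[\langle a,1-c\rangle;\,c,\,1-x]\qquad\text{and}\qquad[\langle c,1-a\rangle;\,x-1,\,-a].$$
By (3.2), equality of their values reads
$$L\Big(\frac{1-c}a,\frac1c\Big)=L\Big(\frac{1-a}c,a\Big).$$
This simplifies to $L(a,1-a)+L(c,1-c)=0$. Taking $a=c<0$ gives $L(c,1-c)=0$ for $c<0$. Taking $c$ sufficiently negative then gives $L(a,1-a)=0$ for all $a\ne0,1$. Since $L$ is alternating, it factors through $K_n(\mathbb R)$. This gives row 6.

### Step 5. Conclusion

Every $\phi\in E_\lambda$ has a potential from the table. By §5 and Proposition 3.1, it is the leading coefficient of the corresponding valuation.

The parameters are recovered from $f$, $L$ and $\psi$, which are determined by $\phi$. The only ambiguity occurs in rows 1 and 2 with $p=1$. There $f$ is a fixed non-zero multiple of $\alpha(s)/s-\alpha(1)$ or of $s\alpha(1/s)-\alpha(1)$, so exactly the linear maps $\alpha$ give zero. ∎

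## 7. Proof of Theorem B

Let $\phi\in E(\nu)$ be measurable. The projections onto the $E_\lambda$ are polynomials in a dilation operator. So each component is measurable, and so is its potential (6.4).

Measurable additive functions are linear, and hence measurable derivations vanish. Thus $f$ is constant in rows 1–4, and $\theta=0$ in row 5. In row 6, measurability makes $L$ a multiple of $\prod\log|x_i|$. Since $L$ is alternating, it is zero. Only multiples of $\chi$ and the potentials $cx^\lambda$ with $\lambda\in\mathcal L$ remain. The latter are realized by the $M_\lambda$.

It remains to prove that $M_\lambda=M_k^{p,m}$ extends continuously to convex bodies. For $k=n$ it is a moment tensor. For $k<n$, apply the Hodge star to one factor $u_F$. The coordinates then have the form
$$\sum_F\int_FR(x)\,dx_I\int_{F^\circ}R'(\xi)\,d\xi_J.$$
Here $R$ and $R'$ are monomials of degrees $p$ and $m$, the index sets $I$ and $J$ have sizes $k$ and $n-k$, and $F$ and $F^\circ$ carry complementary orientations.

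Let $\iota$ denote contraction with the radial vector field on $V^*$. By Stokes' theorem, the second integral is $(m+n-k)^{-1}$ times the integral of $R'(\xi)\,\iota\,d\xi_J$ over the face of $P^*$ dual to $F$. Substitute $\xi=u/(x\cdot u)$ in
$$R(x)R'(\xi)\,dx_I\wedge\iota\,d\xi_J.$$
This gives a smooth $(n-1)$-form on $\{(x,u)\in V\times S^{n-1}:x\cdot u>0\}$. Up to a constant, our coordinate is its integral over the normal cycle of $P$. Faces of dimension other than $k$ contribute nothing, by bidegree in $(x,\xi)$.

The normal cycle of a convex body is additive and weakly continuous in the Hausdorff metric; see [AF]. Near a body containing the origin in its interior, its support stays in a compact subset of $\{x\cdot u>0\}$. The integral therefore defines a continuous valuation on these bodies. It is equivariant because polytopes are dense. ∎

**Remark on the plane.** Theorems A and B are stated for $n\ge3$. For $n=2$, every irreducible representation is a symmetric power, so [HP3] already settles the measurable case. We do not give the full non-measurable planar classification, but the vector case follows from the above.

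For $p=1$ we have $\phi(-P)-\phi(P)=-2\phi(P)$. So Lemma 4.1 with $t=-1$, Proposition 3.1 and §5.1 show that the equivariant valuations $\mathcal P^2\to\mathbb R^2$ are exactly
$$c_1\int_Px\,dx+C^1_\alpha(P)+J\Big(c_2\int_{P^*}\xi\,d\xi+\check C^1_\beta(P)\Big).$$
Here $c_1,c_2\in\mathbb R$, $\alpha,\beta\in\mathrm{Add}$, and $J$ is the rotation by a right angle. This removes measurability from the planar vector theorem of [HP2] as well.

## References

[ABL] N. Arkani-Hamed, Y. Bai, T. Lam, *Positive geometries and canonical forms*, J. High Energy Phys. 2017, no. 11.

[AF] S. Alesker, J. H. G. Fu, *Theory of valuations on manifolds, III*, Trans. Amer. Math. Soc. 360 (2008).

[HP1] C. Haberl, L. Parapatits, *The centro-affine Hadwiger theorem*, J. Amer. Math. Soc. 27 (2014).

[HP2] C. Haberl, L. Parapatits, *Moments and valuations*, Amer. J. Math. 138 (2016); arXiv:1507.01220.

[HP3] C. Haberl, L. Parapatits, *Centro-affine tensor valuations*, Adv. Math. 316 (2017); arXiv:1509.03831.

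[K] S. Kurepa, *The Cauchy functional equation and scalar product in vector spaces*, Glasnik Mat.-Fiz. Astronom. 19 (1964).

[L1] M. Ludwig, *Moment vectors of polytopes*, Rend. Circ. Mat. Palermo (2) Suppl. 70 (2002).

[L2] M. Ludwig, *Ellipsoids and matrix-valued valuations*, Duke Math. J. 119 (2003).

[LM] J. Li, D. Ma, *SL(n) contravariant tensor valuations of orders up to n*, arXiv:2505.12277.

[LR1] M. Ludwig, M. Reitzner, *Elementary moves on triangulations*, Discrete Comput. Geom. 35 (2006).

[LR2] M. Ludwig, M. Reitzner, *SL(n) invariant valuations on polytopes*, Discrete Comput. Geom. 57 (2017).

[M] J. Milnor, *Algebraic K-theory and quadratic forms*, Invent. Math. 9 (1970).

[S] A. A. Suslin, *Homology of $GL_n$, characteristic classes and Milnor K-theory*, Lecture Notes in Math. 1046, Springer, 1984.

[ZC] C. Zeng, X. Cheng, *SL(n)-covariant symmetric tensor valuations on polytopes*, arXiv:2610.22114.

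[ZM] C. Zeng, D. Ma, *SL(n) covariant vector valuations on polytopes*, Trans. Amer. Math. Soc. 370 (2018).
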